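\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{coralpha}[theoremalpha]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lem}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{notations}{Notations}
\newtheorem{defin}[teo]{Definition}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak g}
\newcommand{\tg}{\mathfrak t}
\newcommand{\jg}{\mathfrak j}
\newcommand{\AG}{\mathbb A}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\RR}{\mathcal R}
\newcommand{\M}{\mathcal M}
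\newcommand{\db}{\bar\partial}

\begin{document}
\title{Real opers and an inverse spectral theorem for smooth curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a complex simple adjoint group and $X$ a compact Riemann surface of genus at least $2$. We prove that $X$ is determined by the position of the opers with real monodromy inside the filtered affine space of all $G$-opers. The proof goes through their asymptotic distribution. Away from the Hitchin discriminant, large real opers are arranged along the Bohr--Sommerfeld lattice of the cameral curve. In particular, they satisfy a Weyl law there, for every $G$.
\end{abstract}
\maketitle

\section*{Introduction}
Let $X$ be a compact Riemann surface of genus $g\geq 2$ and let $G$ be a complex simple group of adjoint type. Beilinson and Drinfeld \cite{BD} identified the polynomial functions on the space $\Op_G(X)$ of $G$-opers with the quantum Hitchin Hamiltonians of the Langlands dual group. An oper is called \emph{real} if its monodromy is isomorphic to its complex conjugate. According to the analytic Langlands correspondence, proposed by Teschner \cite{Te} and by Etingof, Frenkel and Kazhdan \cite{EFK1}, \cite{EFK2}, the set
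$$\RR_G(X)\subset \Op_G(X)$$
of real opers should be the joint spectrum of these Hamiltonians on square-integrable half-densities.

Two classical questions can be asked about any spectrum: how it is distributed at infinity, and whether it determines the underlying geometry. For real opers, the answer to the first one is expected to be a Bohr--Sommerfeld rule, see \cite{Te}, \cite{GW}. In this paper we prove such a rule away from the discriminant, for every $G$, and we use it to settle the second question. We work with $\RR_G(X)$ itself, so the correspondence above is never assumed.

Let $d_1\leq\ldots\leq d_r$ be the degrees of $G$. The Fuchsian uniformization of $X$ identifies $\Op_G(X)$ with the Hitchin base
$$\AG=\bigoplus_{i=1}^r\AG_i,\qquad \AG_i:=H^0(X,K^{d_i}),\qquad n:=\dim\AG=(g-1)\dim G.$$
We set $t\cdot a:=(t^{d_1}a_1,\ldots,t^{d_r}a_r)$. The filtration of $\C[\Op_G(X)]$ by the order of the Hamiltonians is the filtration by the degree with respect to this action. As a filtered algebra, $\C[\Op_G(X)]$ depends only on $g$ and on the degrees. Our main result says that the real opers supply the missing information.

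\begin{theoremalpha}[= Theorem \ref{T:torelli}]\label{T:A}
Let $X,X'$ be compact Riemann surfaces of genus at least $2$ and $G,G'$ be simple adjoint groups. Let
$$f:\Op_G(X)\xrightarrow{\sim}\Op_{G'}(X')$$
be induced by an isomorphism of filtered $\C$-algebras. If $f(\RR_G(X))=\RR_{G'}(X')$, then $X$ is isomorphic to $X'$.
\end{theoremalpha}

To describe the distribution of the real opers, we use cameral curves. Let $\AG^\diamondsuit\subset\AG$ be the dense open subset where the cameral curve $X_a$ is smooth. It carries a tautological holomorphic $1$-form $\lambda_a$, with values in a Cartan subalgebra. The directions $b\in\AG$ along which the derivative of $\pi^{-1}\im[\lambda_a]$ is an integral class form a lattice $L_a\subset\AG$, see Definition \ref{D:lattice}. We fix a Lebesgue measure $da$ on $\AG$ and we denote by $\delta(a)$ the inverse of the covolume of $L_a$.

\begin{theoremalpha}[= Theorem \ref{T:lattice}]\label{T:B}
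Let $h_\nu\to0$ be positive numbers and let $a_\nu\to a\in\AG^\diamondsuit$. After passing to a subsequence, the sets
$$\{b\in\AG\;|\;h_\nu^{-1}\cdot(a_\nu+h_\nu b)\in\RR_G(X)\}$$
converge, with multiplicity one, to a translate of $L_a$.
\end{theoremalpha}

\begin{coralpha}[= Corollary \ref{C:weyl}]\label{C:C}
For any continuous function $\psi$ with compact support in $\AG^\diamondsuit$, we have
$$\lim_{h\to0^+}h^{2n}\sum_{c\in\RR_G(X)}\psi(h\cdot c)=\int\psi(a)\,\delta(a)\,da.$$
Moreover, no non-zero polynomial in $c$ and $\bar c$ vanishes on $\RR_G(X)$.
\end{coralpha}

Much is known when $G=\operatorname{PGL}_2$, where opers are projective structures. Faltings \cite{Fa} proved that the real ones are discrete, and Goldman \cite{Go} described them by grafting. Dumas and Wolf \cite{DW} parametrized the projective structures on $X$ by their grafting laminations, and Dumas \cite{Du} compared this parametrization with the one by Schwarzian derivatives. In that case, a law like Corollary \ref{C:C} can be extracted from these works. In higher rank, the principal homomorphism $\operatorname{PGL}_2\to G$ produces real opers, but they all lie in $\AG_1$. To our knowledge, Theorem \ref{T:B} and Corollary \ref{C:C} are new for general $G$, and Theorem \ref{T:A} is new for every $G$.

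Here is the idea of the proof. We view the oper $h^{-1}\cdot a$ as an $h$-connection in the sense of Deligne and Simpson \cite{Si}. When $h\to0$, it tends to the point of the Hitchin section over $a$. The main step is to show that its complex conjugate, viewed as an $h$-connection \emph{on the same Riemann surface}, approaches the same Hitchin fiber. Its position in this abelian variety is, up to a fixed translation,
$$\exp\big(2i\im[\lambda_a]/h\big).$$
This formula is in line with the semiflat picture of Gaiotto, Moore and Neitzke \cite{GMN}. In rank one, a related formula for the Higgs bundles attached to large opers by non-abelian Hodge theory is due to Ott, Swoboda, Wentworth and Wolf \cite{OSWW}. We obtain it by gluing local real structures, made of exponentials and Airy functions. Unlike the flat sections, they have polynomial growth in $h^{-1}$, so no global Stokes graph is needed. The Hitchin fiber is transverse to the Hitchin section, and Theorem \ref{T:B} follows.

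For Theorem \ref{T:A}, we show that the points of $\AG_r$ near which $\delta$ is unbounded are exactly the sections with a multiple zero. The curve is then recovered by projective duality. This last device comes from the Torelli theorems for moduli of bundles of Hwang and Ramanan \cite{HR}, of Biswas, G\'omez and Mu\~noz \cite{BGM} and, for arbitrary $G$, of Fringuelli \cite[\S4]{Fr}.\\

\noindent\textbf{Further questions.} (1) We do not bound the number of real opers near $\AG\setminus\AG^\diamondsuit$. Hence, for a large ball in $\AG$, Corollary \ref{C:C} gives the expected lower bound but not the upper one. (2) In Theorem \ref{T:A}, the groups $G$ and $G'$ necessarily have the same degrees. We do not decide whether the real opers distinguish type $B_r$ from type $C_r$.\\

\noindent\textbf{Outline of the paper.} Section \ref{S:cam} contains the background on opers and cameral covers, and the definition of $L_a$. In Section \ref{S:lim}, we find local equations for the opers among all $h$-connections. The local real structures are constructed in Section \ref{S:loc} and glued in Section \ref{S:glue}. Theorem \ref{T:B} and Corollary \ref{C:C} are proved in Section \ref{S:weyl}, and Theorem \ref{T:A} in Section \ref{S:torelli}.

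\begin{notations}
We write $\g$ for the Lie algebra of $G$ and $\langle\,,\rangle$ for the Killing form. We regard $G$ as a closed subset of $\operatorname{End}(\g)$. We fix a maximal torus $T$, with Lie algebra $\tg$, Weyl group $W$ and cocharacter lattice $\Lambda$. We set $\tg_\R:=\Lambda\otimes\R$ and $T_c:=\exp(i\tg_\R)$. Imaginary parts in $\tg$ are taken with respect to $\tg_\R$. A pinning gives, for each simple root $\alpha$, a homomorphism $\iota_\alpha:\operatorname{SL}_2\to G$ and a triple $e_\alpha,\alpha^\vee,f_\alpha$ in $\g$.
\end{notations}

\begin{notations}
Complex conjugation on $G$ is the antiholomorphic involution $\sigma$ such that $\sigma(\iota_\alpha(x))=\iota_\alpha(\bar x)$. Every element of $W$ has a representative fixed by $\sigma$. A \emph{frame} of a $G$-bundle $F$ is a local section. Extension of the structure group along $\sigma$ gives a smooth bundle $\sigma F$. A frame $\gamma$ and a connection $\nabla$ on $F$ give a frame $\sigma\gamma$ and a connection $\sigma\nabla$ on $\sigma F$. The symbol $O(h^\infty)$ denotes a term which, together with each of its derivatives along $X$, is $O(h^N)$ for all $N$.
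\end{notations}

\section{Opers and cameral covers.}\label{S:cam}
\subsection{Opers.}
Let $(e,2\rho^\vee,e_-)$ be a principal $\mathfrak{sl}_2$-triple and let $e_1=e,\ldots,e_r$ be a basis of the centralizer of $e$ with $[\rho^\vee,e_i]=(d_i-1)e_i$. By \cite{Ko}, there are homogeneous generators $p_1,\ldots,p_r$ of $\C[\g]^G$ such that $p_i(e_-+\sum c_je_j)=c_i$. Let $E$ be the holomorphic $G$-bundle induced from the canonical bundle $K$ by $\rho^\vee$. It is topologically trivial, because $2\rho^\vee$ is a sum of coroots. The Hitchin section is given by the Higgs fields
$$\varphi_a:=e_-+\sum_ia_ie_i\in H^0(X,\ad(E)\otimes K),\qquad a\in\AG.$$

The hyperbolic metric gives a Chern connection $D$ on $E$ and a $(0,1)$-form $\kappa$, the adjoint of $\varphi_0$, with values in the line subbundle of $\ad(E)$ spanned by $e$. The connections
\begin{equation}\label{E:oper}
\nabla_{h,a}:=D+h^{-1}\varphi_a+h\kappa,\qquad h\in\C^*,\ a\in\AG,
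\end{equation}
are flat, and $a\mapsto\nabla_{1,a}$ is the standard identification of $\AG$ with $\Op_G(X)$, see \cite{DFK}. The gauge transformation $\rho^\vee(h^{-1})$ gives $\nabla_{h,a}\cong\nabla_{1,h^{-1}\cdot a}$. Thus
$$h^{-1}\cdot a\in\RR_G(X)\iff\sigma\nabla_{h,a}\cong\nabla_{h,a}.$$

\subsection{Cameral covers.}
The cameral curve $X_a\subset\tg\otimes K$ is defined by the equations $p_i(\lambda)=a_i$. We denote by $\varpi:X_a\to X$ the projection and by $\lambda_a$ the tautological $W$-equivariant $\tg$-valued form. The set $\AG^\diamondsuit$ consists of those $a$ whose discriminant $\prod_\alpha\alpha(\lambda_a)\in H^0(X,K^{rd_r})$ has only simple zeros.

A Higgs bundle is \emph{regular over $a$} if its Higgs field $\varphi$ is regular at every point and $p_i(\varphi)=a_i$ for all $i$. For instance, $(E,\varphi_a)$ is regular over $a$. The gradients of the $p_i$ span the centralizer of a regular element \cite{Ko}. So the kernel $\jg_a$ of $\ad\varphi$ is a subbundle, the image of $\ad\varphi$ is $\jg_a^\perp\otimes K$, and
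\begin{equation}\label{E:j}
\jg_a\cong\bigoplus_{i=1}^rK^{1-d_i}.
\end{equation}
Let $J_a$ be the sheaf of automorphisms of $(E,\varphi_a)$. We set $P_a:=H^1(X,J_a)$, and we denote by $P_a^0$ the image of $H^1(X,\jg_a)$ under the exponential. The following facts can be found in \cite{DG}, \cite{DP}, \cite[\S\S2,4]{Ngo} and \cite[\S\S2,3]{Fr}.

\begin{teo}\label{T:cam}
The set $\AG^\diamondsuit$ is Zariski open and non-empty. For $a\in\AG^\diamondsuit$:
\begin{enumerate}[(i)]
\item $X_a$ is smooth and connected. At a ramification point of $\varpi$, exactly one pair of roots $\pm\alpha$ vanishes on $\lambda_a\in\tg\otimes K$, and the stabilizer is generated by $s_\alpha$. Every root occurs in this way.
\item The sections of $J_a$ over $U$ are the $W$-equivariant holomorphic maps $t:\varpi^{-1}(U)\to T$ such that $\alpha(t)=1$ at the fixed points of $s_\alpha$, for each root $\alpha$. In particular, $\jg_a=(\varpi_*\mathcal O\otimes\tg)^W$ and $H^0(X,J_a)=1$.
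\item By twisting, $P_a$ acts simply transitively on the isomorphism classes of Higgs bundles regular over $a$. The topologically trivial ones form one orbit of $P_a^0$.
\end{enumerate}
\end{teo}

Near a fixed point of $s_\alpha$, we may therefore write
\begin{equation}\label{E:branch}
\lambda_a=\sqrt q\,\alpha^\vee+\zeta,
\end{equation}
where $q$ is a local quadratic differential on $X$ with a simple zero and $\zeta$ is a local holomorphic form on $X$ with values in $\ker\alpha\subset\tg$.

\subsection{The lattice $L_a$.}
For $a\in\AG^\diamondsuit$, set $H_a:=H^1(X_a,\tg_\R)^W$ and let $\Gamma_a\subset H_a$ be the image of $H^1(X,(\varpi_*\Lambda)^W)$. These form a local system of real vector spaces with lattices over $\AG^\diamondsuit$. By Hodge theory, $H_a\to H^1(X,\jg_a)$ is an $\R$-linear isomorphism, so $\dim_\R H_a=2n$ by \eqref{E:j}.

Since $G$ is adjoint, the kernel of each root in $T$ is connected. Hence $\exp:\jg_a\to J_a$ is a surjection of sheaves, with kernel $2\pi i(\varpi_*\Lambda)^W$. We get an isomorphism of compact tori
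$$\epsilon_a:H_a/\Gamma_a\xrightarrow{\sim}P_a^0,\qquad\gamma\mapsto\exp(2\pi i\gamma).$$
For $c$ near $a$, we identify $H_c$ with $H_a$ and we set $\Pi(c):=\pi^{-1}\im[\lambda_c]\in H_a$.

For $b\in\AG$, let $\dot\lambda_b$ be the derivative of $\lambda_{a+tb}$ at $t=0$, taken over a fixed point of $X$. By \eqref{E:branch}, it extends to a holomorphic form on $X_a$. It satisfies
\begin{equation}\label{E:dot}
dp_i(\lambda_a)(\dot\lambda_b)=b_i.
\end{equation}
Consider the Hermitian form $Q_a(b):=i\int_{X_a}\langle\dot\lambda_b\wedge\overline{\dot\lambda_b}\rangle$ on $\AG$.

\begin{defin}\label{D:lattice}
We set $L_a:=\{b\in\AG\,|\,d\Pi_a(b)\in\Gamma_a\}$.
\end{defin}

\begin{lem}\label{L:density}
The map $d\Pi_a:\AG\to H_a$ is an $\R$-linear isomorphism, so $L_a$ is a lattice. The inverse $\delta(a)$ of its covolume is a positive constant times $\det Q_a$, computed in a fixed basis of $\AG$.
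\end{lem}

\begin{proof}
Integrating over cycles which avoid the ramification points, we get $d\Pi_a(b)=\pi^{-1}\im[\dot\lambda_b]$. By \eqref{E:dot} and Hodge theory this map is injective, hence bijective. The cup product is a flat symplectic form on the spaces $H_a$, and $\AG^\diamondsuit$ is connected. So the symplectic covolume of $\Gamma_a$ does not depend on $a$. The pull-back of the cup product along $d\Pi_a$ is a constant multiple of $\im Q_a$, and the formula follows.
\end{proof}

\section{Limits of flat bundles.}\label{S:lim}
In this section, we fix $a\in\AG^\diamondsuit$.

\begin{defin}
An \emph{$h$-connection} is a triple $(h,\eta,\Phi)\in\C\times\Omega^{0,1}(\ad E)\times\Omega^{1,0}(\ad E)$ such that
\begin{equation}\label{E:hconn}
hF_D+hD^{1,0}\eta+\db_E\Phi+[\eta,\Phi]=0.
\end{equation}
For $h\neq0$, this means that $\nabla=D+\eta+h^{-1}\Phi$ is flat. For $h=0$, it means that $(\db_E+\eta,\Phi)$ is a Higgs bundle. We denote by $\M$ the set of gauge equivalence classes of such triples, with the quotient of the $C^\infty$ topology.
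\end{defin}

A flat connection $\nabla$ on any topologically trivial bundle, together with $h\neq0$, defines a point $[h,\nabla]\in\M$. By \eqref{E:oper}, the point $[h,\nabla_{h,c}]$ tends to $(E,\varphi_a)$ as $(h,c)\to(0,a)$. The next lemma is a separation property of $\M$.

\begin{lem}\label{L:compact}
Let $z_\nu$ and $z'_\nu$ be sequences of triples which converge in $C^\infty$ to Higgs bundles $(F,\varphi)$ and $(F',\varphi')$, both regular over $a$. Let $u_\nu$ be a gauge transformation taking $z_\nu$ to $z'_\nu$. Then a subsequence of $u_\nu$ converges in $C^\infty$ to an isomorphism $(F,\varphi)\cong(F',\varphi')$.
\end{lem}

\begin{proof}
We regard $u_\nu$ as a section of $\operatorname{Hom}(\ad F,\ad F')$, with supremum norm $M_\nu$. It solves a linear Cauchy--Riemann equation whose coefficients converge. By elliptic estimates, a subsequence of $u_\nu/M_\nu$ converges in $C^\infty$ to a non-zero holomorphic map $v$. The $(1,0)$-parts give $\ad\varphi'\circ v=v\circ\ad\varphi$. Since $G$ is closed in $\operatorname{End}(\g)$, it is enough to exclude that $M_\nu\to\infty$.

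In that case the image of $v$ is isotropic, because $u_\nu$ preserves the Killing form. The forms $\alpha(\lambda_a)$ are pairwise distinct, since $X_a$ is connected and $W$ acts irreducibly on $\tg$. So, off a finite subset of $X_a$, the pull-back of the image of $v$ is the sum of some root lines and of a subbundle of the centralizer of $\varphi'$. The set of roots which occur is $W$-invariant. If it contained $\alpha$, it would contain $-\alpha$, against isotropy. Therefore $\ad\varphi'\circ v=0$, and $v$ factors through a map $\jg_a^*\to\jg_a$. Such a map vanishes by \eqref{E:j}, a contradiction.
\end{proof}

\begin{prop}\label{P:Y}
There exist an open neighborhood $\mathcal U\subset\M$ of $(E,\varphi_a)$ and a continuous map $Y:\mathcal U\to\C^n$ with the following properties.
\begin{enumerate}[(i)]
\item $Y$ is holomorphic along holomorphic families of triples.
\item $Y([h,\nabla_{h,c}])=0$ for $(h,c)$ near $(0,a)$. Conversely, if $[h_\nu,\nabla_\nu]$ tends to $(E,\varphi_a)$ and $Y([h_\nu,\nabla_\nu])=0$, then $\nabla_\nu\cong\nabla_{h_\nu,c_\nu}$ for large $\nu$, with $c_\nu\to a$.
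\item The map $\ell\mapsto Y(\ell\cdot(E,\varphi_a))$ is a biholomorphism from a neighborhood of $1\in P_a^0$ to a neighborhood of $0$.
\end{enumerate}
\end{prop}

\begin{proof}
We use the Kuranishi slice at $z_0=(0,0,\varphi_a)$, in Sobolev completions of high order. The deformation complex of $z_0$, at fixed $h$, is elliptic and computes the hypercohomology $\mathbb H^*$ of $\ad\varphi_a:\ad(E)\to\ad(E)\otimes K$. By \eqref{E:j}, we have $\mathbb H^0=\mathbb H^2=0$ and an exact sequence
\begin{equation}\label{E:H1}
0\to H^1(X,\jg_a)\to\mathbb H^1\to\AG\to0.
\end{equation}
By the implicit function theorem, a neighborhood of $z_0$ among the solutions of \eqref{E:hconn} is the product of a neighborhood of $1$ in the gauge group and of a complex manifold $\mathcal K$ of dimension $2n+1$. Moreover, $h$ is a submersion on $\mathcal K$ and $\ker dh=\mathbb H^1$ at $z_0$. Let $k$ be the holomorphic projection onto $\mathcal K$.

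Since $H^0(X,J_a)=1$, Lemma \ref{L:compact} shows that a gauge transformation between two triples $C^\infty$-close to $z_0$ is close to $1$. Hence $k$ descends to a continuous injective map on a neighborhood of $(E,\varphi_a)$ in $\M$.

The derivative of $c\mapsto\varphi_c$ splits \eqref{E:H1}. So $(h,c)\mapsto k(h,h\kappa,\varphi_c)$ parametrizes a submanifold of $\mathcal K$ of codimension $n$, whose tangent space is complementary to $H^1(X,\jg_a)$. We define $Y$ by composing $k$ with $n$ local equations of this submanifold. The first two points are then clear. The third holds because $H^1(X,\jg_a)$ is the tangent space to the $P_a^0$-orbit.
\end{proof}

\section{Local real structures.}\label{S:loc}
From now on, $h$ is real and positive. We show that, locally on $X$, an oper and its conjugate are identified by an explicit gauge transformation, up to a negligible error.

\begin{prop}\label{P:local}
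Let $a\in\AG^\diamondsuit$ and $x\in X$. There is a disc $U\ni x$ and there are, for $c$ near $a$ and $h$ small, smooth isomorphisms $\beta:\sigma E|_U\to E|_U$ and $W$-equivariant primitives $S$ of $\lambda_c$ on $\varpi^{-1}(U)$, with the following properties. The function $S$ does not depend on $h$ and is continuous in $c$, and the estimates are uniform in $c$.
\begin{enumerate}[(i)]
\item $\beta_*(\sigma\nabla_{h,c})=\nabla_{h,c}+O(h^\infty)$.
\item Near a point of $U$ which is not a branch point of $X_a$, choose a sheet of $X_c$ and a holomorphic frame $\gamma$ in which $\varphi_c=\lambda_c$, both continuously in $c$. In the frames $\sigma\gamma$ and $\gamma$, we have
$$\beta=\theta\,\exp(-2i\im S/h)+O(h)$$
in the supremum norm. Here $\theta$ takes values in $T_c$, does not depend on $h$, and is continuous in the point and in $c$.
\end{enumerate}
\end{prop}

The proof rests on a normal form. For systems of rank two, this is the classical reduction to the Airy equation at a simple turning point, see \cite{Wa}.

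\begin{lem}\label{L:normal}
There are a disc $U\ni x$, a coordinate $z$ and smooth frames $g_h$ of $E|_U$, depending smoothly on $c$ near $a$ and on $h\geq0$, such that $g_0$ is holomorphic, $\varphi_c=m\,dz$ in the frame $g_0$, and
$$\nabla_{h,c}=d+h^{-1}m\,dz+O(h^\infty)$$
in the frame $g_h$. Here $z$ and $m$ do not depend on $h$, and
\begin{enumerate}[(a)]
\item if $x$ is not a branch point, $m$ is holomorphic with values in $\tg$;
\item if $x$ is a branch point, $m=f_\alpha+ze_\alpha+\zeta(z)$, with $\alpha$ a simple root and $\zeta$ holomorphic with values in $\ker\alpha\subset\tg$.
\end{enumerate}
\end{lem}

\begin{proof}
In case (a), let $m\,dz$ be a branch of $\lambda_c$. In case (b), choose a point over $x$ fixed by a simple reflection $s_\alpha$. We take $\zeta(z)dz$ from \eqref{E:branch}, and $z$ such that $q=z\,dz^2$. In both cases, $m\,dz$ is regular and has the same invariants as $\varphi_c$. The morphism $G\times\g^{\rm reg}\to\g^{\rm reg}\times_{\tg/W}\g^{\rm reg}$ is smooth and surjective \cite[\S2.1]{Ngo}. So $\varphi_c=m\,dz$ in some holomorphic frame near $x$. This frame, and all the choices below, can be taken holomorphic in $c$.

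Locally $\kappa=\db\kappa_0$, with $\kappa_0$ in the same abelian subbundle as $\kappa$. Acting by $\exp(-h\kappa_0)$, we make the frame holomorphic for $\nabla_{h,c}$. By flatness, the connection form is then $(h^{-1}m+O(1))dz$ with holomorphic coefficients.

Let $\jg$ be the centralizer bundle of $m$. We claim that, on a disc centered at $z=0$, every holomorphic $\psi:U\to\g$ is congruent modulo $\jg^\perp$ to the derivative $\xi'$ of a holomorphic section $\xi$ of $\jg$. In case (a), we have $\jg=\tg$ and it suffices to integrate. In case (b), $\jg$ is the orthogonal sum of $\ker\alpha$ and of the line spanned by $m_0:=f_\alpha+ze_\alpha$. The first summand is again handled by integration. For the second one, we have
$$\langle(y\,m_0)',m_0\rangle=\langle e_\alpha,f_\alpha\rangle\,(2zy'+y),$$
and $y\mapsto2zy'+y$ is bijective on the holomorphic functions on the disc. This proves the claim.

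Suppose now that the connection form is $(h^{-1}m+h^j\psi+O(h^{j+1}))dz$, for some $j\geq0$. Multiplying the frame by $\exp(-h^j\xi)$ leaves $m$ unchanged and replaces $\psi$ by $\psi-\xi'$ modulo $\jg^\perp$. This is also true for $j=0$, because $\exp(\jg)$ acts trivially on $\g/\jg^\perp=\jg^*$. By the claim, we may assume that $\psi$ lies in $\jg^\perp$, that is $\psi=[m,\chi]$ with $\chi$ holomorphic. Multiplying the frame by $\exp(-h^{j+1}\chi)$ removes $\psi$.

By induction on $j$, we obtain a formal frame $g_0\exp(\sum_{j\geq1}h^jx_j)$ in which the connection form is $h^{-1}m\,dz$. We shrink $U$ and sum the series by Borel's lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:local}]
We will choose a $G$-valued solution $\Psi$ of $h\Psi'=-m\Psi$ and set
$$B:=\Psi\,\sigma(\Psi)^{-1}.$$
Then $B$ carries the conjugate of $d+h^{-1}m\,dz$ exactly to $d+h^{-1}m\,dz$. We define $\beta$ by $\beta(\sigma g_h)=g_hB$.

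\noindent\underline{Case (a).} We take $\Psi=\exp(-S/h)$, with $S'=m$. Then $B=\exp(-2i\im S/h)$ has values in $T_c$.

\noindent\underline{Case (b).} Let $\omega=e^{2\pi i/3}$ and $y_j(s):=C\omega^j\operatorname{Ai}(\omega^js)$, for $j\in\mathbb Z/3$. These functions solve $y''=sy$, and $y_0+y_1+y_2=0$. So the matrices
$$A_j(s):=\begin{pmatrix}-y_j'&-y_{j+1}'\\y_j&y_{j+1}\end{pmatrix}\qquad\text{satisfy}\qquad A_{j+1}=A_j\begin{pmatrix}0&-1\\1&-1\end{pmatrix}.$$
We choose the constant $C$ so that $\det A_j=1$. Let $Z$ be a primitive of $\zeta$ with values in $\ker\alpha$. The functions
$$\Psi_j:=\exp(-Z/h)\;\iota_\alpha\Big(\diag(h^{1/6},h^{-1/6})\,A_j(h^{-2/3}z)\Big)$$
solve $h\Psi'=-m\Psi$. They differ by right multiplication by $\sigma$-fixed elements, so they all give the same $B$.

The asymptotic formulas for $\operatorname{Ai}$ and $\operatorname{Ai}'$ hold uniformly on closed subsectors of $|\arg s|<\pi$, see \cite[Ch.~11]{Ol}. On closed subsectors of $-\pi<\arg(\omega^js)<\pi/3$, and for suitable branches, they give
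\begin{equation}\label{E:airy}
A_j(s)=\diag(s^{1/4},s^{-1/4})\,\big(C_j+O(|s|^{-3/2})\big)\,\diag\big(e^{-\frac23s^{3/2}},e^{\frac23s^{3/2}}\big),
\end{equation}
with $C_j\in\operatorname{SL}_2(\C)$ constant. The three sectors cover $\C^*$. In the product $A_j\overline{A_j}^{-1}$, the exponentials combine into factors of modulus one. Hence this product is $O(1+|s|^{1/2})$ on $\C$. We set $S:=\frac23z^{3/2}\alpha^\vee+Z$.

\noindent\fbox{(i)} In both cases, $B$ and $B^{-1}$ are $O(h^{-N_0})$ on $U$, for some $N_0$. By the equation $h\,dB=-mB\,dz+B\sigma(m)\,d\bar z$, each derivative costs only one more power of $h$. So conjugation by $B$ preserves $O(h^\infty)$, and (i) follows from Lemma \ref{L:normal}.

\noindent\fbox{(ii)} In both cases, $S$ extends to a $W$-equivariant primitive of $\lambda_c$. Away from the branch point, and for a suitable $j$ in case (b), formula \eqref{E:airy} gives
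$$\Psi=(\gamma_0+O(h))\exp(-S/h),$$
where $\gamma_0$ does not depend on $h$ and $\Ad(\gamma_0^{-1})m=S'$. In case (a), we have $\gamma_0=1$. The frames $g_0\gamma_0$ and $\gamma$ both diagonalize $\varphi_c$. So $g_0\gamma_0=\gamma\tau\dot w$, where $\tau$ has values in $T$ and $\dot w$ is a $\sigma$-fixed representative of an element of $W$. Evaluating $S$ on the chosen sheet, we get
$$g_h\Psi=\gamma\,(1+O(h))\,\tau\exp(-S/h)\,\dot w.$$
By definition, $\beta$ sends $\sigma(g_h\Psi)$ to $g_h\Psi$. This gives (ii), with $\theta=\tau\sigma(\tau)^{-1}$.
\end{proof}

\section{The limit of the conjugate oper.}\label{S:glue}
In this section, we fix $a\in\AG^\diamondsuit$. The bundle $\sigma E$ is topologically trivial, so the conjugates of the opers define points of $\M$.

\begin{prop}\label{P:limit}
There exists $\theta_a\in P_a^0$ with the following property. Let $h_\nu\to0$ and $c_\nu\to a$, and assume that $\epsilon_a(\Pi(c_\nu)/h_\nu)$ converges to $\ell\in P_a^0$. Then:
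\begin{enumerate}[(i)]
\item $[h_\nu,\sigma\nabla_{h_\nu,c_\nu}]$ converges to $(\theta_a\ell)\cdot(E,\varphi_a)$ in $\M$;
\item if $\sigma\nabla_{h_\nu,c_\nu}\cong\nabla_{h_\nu,c'_\nu}$ for some $c'_\nu\to a$, then $\theta_a\ell=1$ and $c'_\nu-c_\nu=o(h_\nu)$.
\end{enumerate}
\end{prop}

\begin{proof}
It is enough to prove that each subsequence has a further subsequence for which the assertions hold. We often omit the index $\nu$.

Cover $X$ by finitely many convex hyperbolic discs $U_i$ as in Proposition \ref{P:local}, in such a way that each branch point of $X_a$ lies in the closure of only one of them. Let $\beta_i,S_i,\theta_i$ be the corresponding data. For $c$ near $a$, we identify the sheets of $X_c$ and $X_a$ over the intersections $U_i\cap U_j$. The locally constant functions $S_j-S_i$ then form a \v Cech cocycle which represents $[\lambda_c]$ in $H_a\otimes\C$.

\noindent\fbox{(i)} Set $u_{ij}:=\beta_i\beta_j^{-1}$. The flat bundle $(\sigma E,\sigma\nabla_{h,c})$ is obtained by gluing along the $u_{ij}$ the bundles $E|_{U_i}$, endowed with connections $\nabla_{h,c}+O(h^\infty)$. In a frame which diagonalizes $\varphi_c$, we have
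$$u_{ij}=\theta_i\theta_j^{-1}\,t_{ij}+O(h),\qquad t_{ij}:=\exp\big(2i\im(S_j-S_i)/h\big).$$
The cocycle $(t_{ij})$ belongs to the compact Lie group of locally constant $T_c$-valued cocycles of $J_a$. This group maps continuously to $P_a$, and the class of $(t_{ij})$ is $\epsilon_a(\Pi(c)/h)$. So we may assume that $(t_{ij})$ converges to a cocycle $(t^0_{ij})$ of class $\ell$.

It follows that $u_{ij}$ converges locally uniformly to $u^0_{ij}:=\theta_{ij}t^0_{ij}$, where $\theta_{ij}$ is the value of $\theta_i\theta_j^{-1}$ at $c=a$. Each $u_{ij}$ intertwines two connections whose $(0,1)$-parts tend to $\db_E$. By elliptic estimates, the convergence is $C^\infty$ and $u^0_{ij}$ is holomorphic. Thus $(u^0_{ij})$ and $(\theta_{ij})$ are cocycles of $J_a$ with values in $T_c$. The second one does not depend on the sequence. Let $\theta_a\in P_a$ be its class.

Cocycles which are $C^\infty$-close differ by a small smooth coboundary, as one sees with a partition of unity. So, on a slightly smaller cover, there are gauge transformations $w_i\to1$ with $w_iu_{ij}=u^0_{ij}w_j$. The maps $w_i\beta_i$ identify $\sigma E$ with the bundle underlying $(\theta_a\ell)\cdot(E,\varphi_a)$. Under this identification, the $h$-connections of $\sigma\nabla_{h,c}$ converge in $C^\infty$ to this Higgs bundle. In particular it is topologically trivial, and $\theta_a\in P_a^0$ by Theorem \ref{T:cam}(iii).

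\noindent\fbox{(ii)} Let $\beta:\sigma\nabla_{h,c}\to\nabla_{h,c'}$ be an isomorphism and set $v_i:=\beta\beta_i^{-1}$. By Lemma \ref{L:compact}, we may assume that $v_i$ converges in $C^\infty$, on the smaller cover, to a section $v_i^0$ of $J_a$. We have $v_i^0u^0_{ij}=v_j^0$, so $\theta_a\ell=1$.

The $u_{ij}^0$ take values in $T_c$. Hence, for any character $\chi$ of $T$, the functions $\log|\chi(v_i^0)|$ glue to a harmonic function on $X_a$, which must be constant. So the $v_i^0$, viewed as holomorphic maps to $T$, are locally constant.

Let $v$ be one of the $v_i$, restricted to a small disc without branch points. It carries $\nabla_{h,c}+O(h^\infty)$ to $\nabla_{h,c'}$. Comparing the $(1,0)$-parts, we get
$$\Ad(v^{-1})\varphi_{c'}=\varphi_c-h\,v^{-1}D^{1,0}v+O(h^\infty).$$
Applying the invariant polynomial $p_k$ gives
$$(c'_k-c_k)/h=-dp_k(\varphi_c)\big(v^{-1}D^{1,0}v\big)+O(h).$$
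Take a frame which diagonalizes $\varphi_a$, and let $A$ be the connection form of $D^{1,0}$ in it. The limit $v^0$ is a constant element of $T$, so $v^{-1}D^{1,0}v$ tends to $\Ad(v^0)^{-1}A-A$. This has no component along $\tg$, while $dp_k(\varphi_a)$ vanishes on the root spaces. So $(c'-c)/h$ tends to zero on a disc. Since $\AG$ is a finite-dimensional space of holomorphic sections, it tends to zero in $\AG$.
\end{proof}

\section{The distribution of real opers.}\label{S:weyl}
We say that subsets $R_\nu\subset\AG$ \emph{converge with multiplicity one} to a closed discrete set $L$ if $\sum_{b\in R_\nu}\psi(b)\to\sum_{b\in L}\psi(b)$ for any continuous $\psi\geq0$ with compact support.

\begin{teo}\label{T:lattice}
Let $h_\nu\to0$ and $a_\nu\to a\in\AG^\diamondsuit$. After passing to a subsequence, the sets
$$R_\nu:=\{b\in\AG\;|\;h_\nu^{-1}\cdot(a_\nu+h_\nu b)\in\RR_G(X)\}$$
converge with multiplicity one to a translate of $L_a$.
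\end{teo}

\begin{proof}
Since $P_a^0$ is compact, we may assume that $\epsilon_a(\Pi(a_\nu)/h_\nu)\to\ell_0$. By Lemma \ref{L:density}, the map
$$\ell:\AG\to P_a^0,\qquad\ell(b):=\theta_a\,\ell_0\,\epsilon_a(d\Pi_a(b)),$$
is a covering and $L:=\ell^{-1}(1)$ is a translate of $L_a$. Write $\nabla_\nu(b):=\nabla_{h_\nu,a_\nu+h_\nu b}$. If $b_\nu\to b$, then
$$\Pi(a_\nu+h_\nu b_\nu)/h_\nu=\Pi(a_\nu)/h_\nu+d\Pi_a(b)+o(1).$$
So Proposition \ref{P:limit}(i) gives
\begin{equation}\label{E:conv}
[h_\nu,\sigma\nabla_\nu(b_\nu)]\longrightarrow\ell(b)\cdot(E,\varphi_a).
\end{equation}

\noindent\underline{First step: the limit points.} If $b_\nu\in R_\nu$ converges to $b$ along a subsequence, then $b\in L$ by Proposition \ref{P:limit}(ii). It remains to show that a small closed ball $V$ around a point $b_0\in L$ contains exactly one point of $R_\nu$, for large $\nu$.

\noindent\underline{Second step: uniqueness.} By Proposition \ref{P:Y}(iii), we may choose $V$ so that $Y_\infty(b):=Y(\ell(b)\cdot(E,\varphi_a))$ is defined on $V$, vanishes only at $b_0$ and has invertible differential there. By \eqref{E:conv}, the maps
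$$Y_\nu(b):=Y([h_\nu,\sigma\nabla_\nu(b)])$$
are defined on $V$ for large $\nu$ and converge uniformly to $Y_\infty$. The connection $\sigma\nabla_\nu(b)$ depends antiholomorphically on $b$, hence so does $Y_\nu$. Therefore the convergence is $C^1$ near $b_0$. For large $\nu$, the map $Y_\nu$ thus has exactly one zero $b_\nu$ in $V$, and $b_\nu\to b_0$. By Proposition \ref{P:Y}(ii), every point of $R_\nu\cap V$ is a zero of $Y_\nu$.

\noindent\underline{Third step: existence.} By the converse part of Proposition \ref{P:Y}(ii), we have $\sigma\nabla_\nu(b_\nu)\cong\nabla_{h_\nu,c'_\nu}$, with $c'_\nu\to a$. By Proposition \ref{P:limit}(ii), we may write $c'_\nu=a_\nu+h_\nu b'_\nu$, with $b'_\nu\to b_0$. Conjugating the isomorphism, we get $\sigma\nabla_\nu(b'_\nu)\cong\nabla_\nu(b_\nu)$. So $b'_\nu$ is also a zero of $Y_\nu$ in $V$. Hence $b'_\nu=b_\nu$, which means that $b_\nu\in R_\nu$.
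\end{proof}

\begin{cor}\label{C:weyl}
For any continuous function $\psi$ with compact support in $\AG^\diamondsuit$, we have
$$\lim_{h\to0^+}h^{2n}\sum_{c\in h\cdot\RR_G(X)}\psi(c)=\int\psi(a)\,\delta(a)\,da.$$
Moreover, no non-zero polynomial in $c$ and $\bar c$ vanishes on $\RR_G(X)$.
\end{cor}

\begin{proof}
Fix a continuous function $\chi\geq0$ on $\AG$, with compact support and integral one. Set $\chi_M(b):=M^{-2n}\chi(b/M)$ and
$$N_h(a):=\sum_{c\in h\cdot\RR_G(X)}\chi_M\big((c-a)/h\big).$$
Let $\Omega\subset\AG^\diamondsuit$ be a compact neighborhood of the support of $\psi$, and let $\varepsilon>0$. For $M$ large, the sum of $\chi_M$ over any translate of $L_a$ is within $\varepsilon$ of $\delta(a)$, for all $a\in\Omega$. Fix such an $M$. By Theorem \ref{T:lattice} and the compactness of $\Omega$, we have $|N_h-\delta|\leq2\varepsilon$ on $\Omega$, for $h$ small. On the other hand,
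$$\int\psi(a)N_h(a)\,da=h^{2n}\sum_{c\in h\cdot\RR_G(X)}\int\psi(c-hb)\chi_M(b)\,db.$$
The same identity for the characteristic function of $\Omega$ shows that only $O(h^{-2n})$ points $c$ lie near the support of $\psi$. The inner integral is $\psi(c)+o(1)$, uniformly in $c$. We conclude by letting $h\to0$ and then $\varepsilon\to0$.

Let $F$ be a non-zero polynomial in $c,\bar c$ of weighted degree $m$ which vanishes on $\RR_G(X)$. Then $h^mF(h^{-1}\cdot c)$ vanishes on $h\cdot\RR_G(X)$ and converges to the leading part of $F$. By Theorem \ref{T:lattice}, this leading part vanishes on $\AG^\diamondsuit$, which is absurd.
\end{proof}

\section{Torelli Theorem.}\label{S:torelli}
\begin{teo}\label{T:torelli}
Let $f:\Op_G(X)\to\Op_{G'}(X')$ be induced by an isomorphism of filtered $\C$-algebras. If $f(\RR_G(X))=\RR_{G'}(X')$, then $X\cong X'$.
\end{teo}

We first locate the singularities of the density. Let $\mathbb D\subset\AG$ be the closed set of those points in every neighborhood of which $\delta:\AG^\diamondsuit\to\R$ is unbounded.

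\begin{lem}\label{L:sing}
The set $\mathbb D\cap\AG_r$ consists of the sections of $K^{d_r}$ which vanish to order at least two at some point of $X$.
\end{lem}

\begin{proof}
By \eqref{E:dot}, the forms $Q_c$ are bounded below by a fixed positive definite form, when $c$ stays in a bounded subset of $\AG$. So, by Lemma \ref{L:density}, $\delta$ is bounded near a point if and only if $Q_c(b)$ is bounded near it, for each $b\in\AG$.

Let $a=(0,\ldots,0,a_r)$, with $a_r\neq0$. Its discriminant is a non-zero multiple of $a_r^{\,r}$, see \cite[Lemma 1.4]{Fr}. Away from the zeros of $a_r$, a branch of $\lambda_a$ is $a_r^{1/d_r}t_0$, for a fixed regular element $t_0\in\tg$.

\noindent\fbox{$\supset$} Suppose that $a_r$ vanishes to order $m\geq2$ at $z=0$. Take $b\in\AG_r$ not vanishing there. At the point $a$, we have $\dot\lambda_b=b\lambda_a/(d_ra_r)$, which has size $|z|^{-m(1-1/d_r)}$. As $m(1-1/d_r)\geq1$, it is not square-integrable. By Fatou's lemma, $Q_c(b)\to\infty$ when $c\to a$ in $\AG^\diamondsuit$. So $a\in\mathbb D$. Since $\mathbb D$ is closed, it also contains $0$.

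\noindent\fbox{$\subset$} Suppose that the zeros of $a_r$ are simple. Let $c\in\AG^\diamondsuit$ be close to $a$ and let $b\in\AG$. Outside fixed small discs around these zeros, and on their boundaries, $\dot\lambda_b$ is bounded uniformly in $c$. Let $\Delta$ be one of the discs, and consider on it the sheaf $\mathcal V:=(\varpi_*\tg)^W$ of the cover $X_c\to X$.

The disc contains exactly $r$ branch points. The stalk of $\mathcal V$ has dimension $r-1$ at these points and $r$ elsewhere. So the Euler characteristic of $\mathcal V$ is $r(1-r)+r(r-1)=0$. The monodromy along $\partial\Delta$ is the same as for $a$. It is an element of $W$ with the regular eigenvector $t_0$, for the eigenvalue $e^{2\pi i/d_r}$. By \cite[Theorem 4.2]{Sp}, its eigenvalues are the numbers $e^{2\pi i(1-d_j)/d_r}$, and none of them is $1$. So $H^0(\Delta,\mathcal V)=0$, and hence $H^1(\Delta,\mathcal V)=0$.

Thus $\dot\lambda_b=d\Theta$ on $\Sigma:=\varpi^{-1}(\Delta)$, for a holomorphic function $\Theta$. By Stokes' theorem, the contribution of $\Sigma$ to $Q_c(b)$ is $i\int_{\partial\Sigma}\langle\Theta,d\bar\Theta\rangle$. On each boundary circle, we may subtract from $\Theta$ one of its values without changing the integral. So the contribution is at most $(\int_{\partial\Sigma}|\dot\lambda_b|)^2$, which is bounded uniformly in $c$. Hence $a\notin\mathbb D$.
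\end{proof}

\begin{proof}[Proof of Theorem \ref{T:torelli}]
We use primes for the objects attached to $(X',G')$. Since $f$ and $f^{-1}$ respect the filtrations, the maps $f_h(a):=h\cdot f(h^{-1}\cdot a)$ converge locally uniformly, together with their inverses, to a $\C^*$-equivariant polynomial isomorphism $f_0:\AG\to\AG'$. By hypothesis, $f_h$ maps $h\cdot\RR_G(X)$ onto $h\cdot\RR_{G'}(X')$.

Let $\psi$ be continuous with compact support in $\AG'^{\diamondsuit}\cap f_0(\AG^\diamondsuit)$. Then $\psi\circ f_h$ converges uniformly to $\psi\circ f_0$, with supports in a fixed compact subset of $\AG^\diamondsuit$. Applying Corollary \ref{C:weyl} on both sides, we get
$$\int\psi\,\delta'\,da'=\int(\psi\circ f_0)\,\delta\,da.$$
The Jacobian of $f_0$ is constant. So $\delta'\circ f_0$ is a positive constant multiple of $\delta$ on a dense open set. As $\delta$ and $\delta'$ are continuous where they are defined, it follows that $f_0(\mathbb D)=\mathbb D'$.

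The derivative of $f_0$ at the origin identifies the weight spaces of $\AG$ and $\AG'$. The lowest and the highest degree of a simple group both occur once. Comparing the weight $2$ we get $g=g'$, and then $G$ and $G'$ have the same degrees. By equivariance, $f_0$ restricts to a linear isomorphism $\AG_r\to\AG'_r$. By Lemma \ref{L:sing}, it matches the sections having a multiple zero.

If $(g,d_r)\neq(2,2)$, the bundle $K^{d_r}$ is very ample, and these sections form the cone over the dual variety of $X\subset\mathbb P(\AG_r^*)$. The same holds for $X'$. By biduality, $X\cong X'$.

If $(g,d_r)=(2,2)$, the space $\AG_r$ consists of the quadratic forms on the line $\mathbb P^1$ of which $X$ is a double cover. Such a form has a multiple zero on $X$ if and only if it has a double root or it vanishes at a branch point. So $\mathbb P(\mathbb D)$ is the union of a conic and of six tangent lines. The conic, with its six points of tangency, is isomorphic to $\mathbb P^1$ with the six branch points. This determines $X$.
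\end{proof}

\begin{thebibliography}{99}
\bibitem{BD} A. Beilinson and V. Drinfeld, \emph{Quantization of Hitchin's integrable system and Hecke eigensheaves}, preprint.
\bibitem{BGM} I. Biswas, T. L. G\'omez and V. Mu\~noz, \emph{Automorphisms of moduli spaces of vector bundles over a curve}, Expo. Math. 31 (2013).
\bibitem{DG} R. Donagi and D. Gaitsgory, \emph{The gerbe of Higgs bundles}, Transform. Groups 7 (2002).
\bibitem{DP} R. Donagi and T. Pantev, \emph{Langlands duality for Hitchin systems}, Invent. Math. 189 (2012).
\bibitem{Du} D. Dumas, \emph{The Schwarzian derivative and measured laminations on Riemann surfaces}, Duke Math. J. 140 (2007).
\bibitem{DW} D. Dumas and M. Wolf, \emph{Projective structures, grafting and measured laminations}, Geom. Topol. 12 (2008).
\bibitem{DFK} O. Dumitrescu, L. Fredrickson, G. Kydonakis, R. Mazzeo, M. Mulase and A. Neitzke, \emph{From the Hitchin section to opers through nonabelian Hodge}, J. Differential Geom. 117 (2021).
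\bibitem{EFK1} P. Etingof, E. Frenkel and D. Kazhdan, \emph{An analytic version of the Langlands correspondence for complex curves}, Proc. Sympos. Pure Math. 103.2 (2021).
\bibitem{EFK2} P. Etingof, E. Frenkel and D. Kazhdan, \emph{Hecke operators and analytic Langlands correspondence for curves over local fields}, Duke Math. J. 172 (2023).
\bibitem{Fa} G. Faltings, \emph{Real projective structures on Riemann surfaces}, Compositio Math. 48 (1983).
\bibitem{Fr} R. Fringuelli, \emph{Automorphisms of moduli spaces of principal bundles over a smooth curve}, arXiv preprint (2021).
\bibitem{GMN} D. Gaiotto, G. W. Moore and A. Neitzke, \emph{Wall-crossing, Hitchin systems, and the WKB approximation}, Adv. Math. 234 (2013).
\bibitem{GW} D. Gaiotto and E. Witten, \emph{Gauge theory and the analytic form of the geometric Langlands program}, Ann. Henri Poincar\'e 25 (2024).
\bibitem{Go} W. M. Goldman, \emph{Projective structures with Fuchsian holonomy}, J. Differential Geom. 25 (1987).
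\bibitem{HR} J.-M. Hwang and S. Ramanan, \emph{Hecke curves and Hitchin discriminant}, Ann. Sci. \'Ecole Norm. Sup. 37 (2004).
\bibitem{Ko} B. Kostant, \emph{Lie group representations on polynomial rings}, Amer. J. Math. 85 (1963).
\bibitem{Ngo} B. C. Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES 111 (2010).
\bibitem{Ol} F. W. J. Olver, \emph{Asymptotics and special functions}, Academic Press, 1974.
\bibitem{OSWW} A. Ott, J. Swoboda, R. Wentworth and M. Wolf, \emph{Higgs bundles, harmonic maps and pleated surfaces}, Geom. Topol. 28 (2024).
\bibitem{Si} C. Simpson, \emph{The Hodge filtration on nonabelian cohomology}, Proc. Sympos. Pure Math. 62.2 (1997).
\bibitem{Sp} T. A. Springer, \emph{Regular elements of finite reflection groups}, Invent. Math. 25 (1974).
\bibitem{Te} J. Teschner, \emph{Quantisation conditions of the quantum Hitchin system and the real geometric Langlands correspondence}, in Geometry and Physics, Vol.~I, Oxford Univ. Press, 2018.
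\bibitem{Wa} W. Wasow, \emph{Linear turning point theory}, Springer, 1985.
\end{thebibliography}
\end{document}
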